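\documentclass[10pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\g{\ensuremath{\mathfrak{g}}}
\def\V{\mathbf{V}}
\def\W{\mathbf{W}}
\def\U{\mathbf{U}}
\def\bS{\mathbf{S}}
\def\bv{\mathbf{v}}
\def\bu{\mathbf{u}}
\def\be{\mathbf{e}}
\def\ke{{\tilde e}}
\def\kf{{\tilde f}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inc}{in}
\DeclareMathOperator{\out}{out}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Tableaux and toric degenerations]{Quiver Varieties, Tableaux and
Toric Degenerations of Flag Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every flag variety, including those of exceptional type,
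degenerates inside its Pl\"ucker embedding to a Gorenstein toric Fano
variety whose ideal has a quadratic Gr\"obner basis. The proof describes
generic points of graded quiver varieties by tableaux whose columns lie
in the fundamental crystals. For every symmetrizable Kac-Moody algebra
and every periodic sequence of simple roots, we also show that the
polyhedral realization of a highest weight crystal is additive in the
highest weight, and we determine inequalities defining it.
\end{abstract}

\maketitle

\section*{Introduction}
In \cite{S03}, Savage identified two realizations of the highest weight
crystals of types $A$ and $D$, one on the irreducible components of
Nakajima's quiver varieties and the other on Young tableaux. His method
is to assemble a generic point of a component from its tableau. The
entries give small modules, and the component is the closure of the set
of extensions in which earlier pieces map only into later ones. The
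Kashiwara operators are then computed from generic ranks. In the present
paper we carry out such a construction in arbitrary type, for quiver
varieties with an additional grading, and use it to answer a question
about flag varieties.

Let $G$ be a simply connected semisimple group. The question is whether
$G/B$ can be degenerated to a normal toric variety without leaving its
Pl\"ucker embedding in $\prod_i \PP(V(\omega_i))$. In the language of
\cite{KM19}, one wants the Pl\"ucker coordinates to form a Khovanskii
basis. Combinatorially, one wants polytopes $\Delta(\lambda)$ whose
lattice points index bases of the modules $V(\lambda)$, in such a way
that the lattice points of $\Delta(\lambda+\mu)$ are exactly the sums of
those of $\Delta(\lambda)$ and $\Delta(\mu)$.

In \cite{GL96}, Gonciulea and Lakshmibai constructed such degenerations
in type $A$ and for minuscule $G/P$; see also \cite{KoM05}. Caldero
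\cite{C02} and Alexeev and Brion \cite{AB04} obtained toric
degenerations in all types from string polytopes. However, string
polytopes need not have integral vertices, and the limit need not lie in
the Pl\"ucker space. The degenerations of Chiriv\`i \cite{Ch00} remain
in that space, but the limit is in general reducible. Additive families
of polytopes have since been found for the classical groups and $G_2$,
by arguments that depend on the type
\cite{FFL11a,FFL11b,Go15,Go19,M19,Fu19}. A general framework was set up
in \cite{FaFL17}, and we refer to \cite{Fo26,HKL26} for recent work in
classical types. As far as we know, no construction has been given for
the full flag varieties of types $F_4$, $E_6$, $E_7$ and $E_8$.

We answer the question for all $G$ at once. Let $D(\lambda)$ be the
polyhedral realization \cite{NZ97,Na99} of the crystal $B(\lambda)$ for
the sequence $1,2,\dots,n,1,2,\dots$. For every symmetrizable Kac-Moody
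algebra we prove that
\[
D(\lambda+\mu)=D(\lambda)+D(\mu),
\]
and that each element has exactly one decomposition on which an explicit
bilinear form vanishes (Theorem~\ref{thm:split}). Thus $D(\lambda)$ is
enumerated by tableaux, with a standardness condition that involves only
two columns at a time. It follows that the Pl\"ucker coordinates form a
Khovanskii basis and that the toric limit has a quadratic Gr\"obner basis
(Theorems~\ref{thm:toric} and \ref{thm:degen}). The limit is a Gorenstein
Fano variety (Corollary~\ref{cor:fano}). We also show that $D(\lambda)$
is cut out by inequalities indexed by the fundamental crystals of the
Langlands dual algebra (Theorem~\ref{thm:ineq}). This establishes the
positivity assumption of Nakashima and Zelevinsky \cite{NZ97} for
periodic sequences in every type. It gives the description of
$B(\infty)$ conjectured by Kanakubo \cite{Kan25}, who had verified it in
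the classical, rank two and classical affine types.

Several of our ingredients come from the theory of $q$-characters. Graded
quiver varieties, their smoothness and connectedness, and our bilinear
form are due to Nakajima \cite{N01,N04}. So is their relation to crystals
of monomials \cite{N03}; see also \cite{K03}. We include proofs of what
we need. Products of monomial crystals in simply laced type were studied
in \cite{KTWWY19,Gi21}. In that case the displayed equality of sets is
implicit in those papers once monomials are rewritten as arrays, although
we have not seen it applied to polytopes or degenerations. What we add is
the canonical decomposition, which carries the result to the non-symmetric
types and produces the Gr\"obner basis, together with the inequalities and
the consequences for flag varieties. Vinberg's original form of the
question (see \cite{Go19}) asks for bases of Poincar\'e-Birkhoff-Witt
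monomials. We do not settle that form.

The sections are arranged in the following way. In
Section~\ref{sec:arrays} we recall the crystal structure on arrays, and in
Section~\ref{sec:qv} we introduce the graded quiver varieties. The two are
compared in Section~\ref{sec:ident}. Generic points are described in
Section~\ref{sec:generic}, and in Section~\ref{sec:enum} we pass to
arbitrary type and obtain the enumeration by tableaux.
Section~\ref{sec:ineq} contains the inequalities. Finally, the toric
degenerations are constructed in Section~\ref{sec:toric}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Crystal action on arrays}
\label{sec:arrays}

We begin with the polyhedral realization of highest weight crystals.
Proofs of the quoted facts can be found in \cite{K93a,NZ97,Na99}.

Let \g\ be a symmetrizable Kac-Moody algebra with index set
$I=\{1,\dots,n\}$, numbered in any way, and Cartan matrix
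$a_{ij}=\langle h_i,\alpha_j\rangle$. Fix positive integers $m_i$ with
$m_ia_{ij}=m_ja_{ji}$, taking $m_i=1$ if the matrix is symmetric. For a
dominant integral weight $\lambda$ we write
$\lambda_i=\langle h_i,\lambda\rangle$.

A \emph{position} is a pair $p=(i,k)$ with $i\in I$ and $k\ge1$, and $k$
is its \emph{level}. Positions are ordered by
\[
(1,1)<(2,1)<\dots<(n,1)<(1,2)<(2,2)<\cdots.
\]
An \emph{array} is a family $\bv=(v_p)$ with finitely many nonzero
entries. The entries are integers unless we say otherwise, and we put
$v_{i,0}=0$. The unit arrays are denoted by $\be_{i,k}$. We write
$|\bv|=\sum v_p$ and $\bu\cdot\bv=\sum u_pv_p$, and $\bu\le\bv$ means that
$u_p\le v_p$ for all $p$. Define
\begin{gather*}
\gamma_{i,k}(\lambda,\bv)=\delta_{k,1}\lambda_i-v_{i,k}-v_{i,k-1}
-\sum_{j<i}a_{ij}v_{j,k}-\sum_{j>i}a_{ij}v_{j,k-1},\\
d(\bu;\lambda,\bv)=\sum_{i,k}m_i\,u_{i,k}\,\gamma_{i,k}(\lambda,\bv).
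\end{gather*}
Thus $d$ is linear in $\bu$ and linear in the pair $(\lambda,\bv)$. Adding
$\be_{i,k}$ to $\bv$ lowers $\gamma_{i,k}$ and $\gamma_{i,k+1}$ by one and
does not change the other $\gamma_{i,l}$.

A superscript $\vee$ will indicate that an object is defined using the
transposed Cartan matrix. Comparing the coefficients of the entries of
$\bv$, we find that for every $s\ge0$
\begin{multline}
\label{eq:adjoint}
\sum_j\mu_jv_{j,s}+\sum_{j,\,k\ge1}u_{j,k}\,\gamma_{j,k+s}(\lambda,\bv)\\
=\delta_{s,0}\sum_j\lambda_ju_{j,1}
+\sum_{j,\,k\ge0}\gamma^\vee_{j,k+1}(\mu,\bu)\,v_{j,k+s}.
\end{multline}

For $k\ge0$ let $\sigma_{i,k}=-\sum_{l>k}\gamma_{i,l}(\lambda,\bv)$. If
$k\ge1$ then
\[
\sigma_{i,k}=v_{i,k}+\sum_{(j,l)>(i,k)}a_{ij}v_{j,l}.
\]
Let $k\ge0$ be the smallest index at which $\sigma_{i,k}$ is maximal. We
set $\kf_i\bv=\bv+\be_{i,k}$ if $k\ge1$, and leave $\kf_i\bv$ undefined if
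$k=0$. This is the usual signature rule, applied to the word in which
level $k$ contributes $|\gamma_{i,k}|$ copies of the sign of
$\gamma_{i,k}$ and the levels are read in decreasing order. Let
$D(\lambda)$ be the set of arrays obtained from the zero array by the
operators $\kf_i$.

Identify $B(\lambda)$ with the set of $b\in B(\infty)$ such that
$\varepsilon_i^*(b)\le\lambda_i$ for all $i$. Given $b\in B(\infty)$, apply
$\ke_1^*$ as many times as possible, then $\ke_2^*$, and so on cyclically.
The numbers of applications form an array $\Psi(b)$.

\begin{prop}[\cite{K93a,Na99}]
\label{prop:embedding}
The map $\Psi$ is injective. It sends $B(\lambda)$ onto $D(\lambda)$ and
intertwines the operators $\kf_i$ on these two sets.
\end{prop}

The following criterion will be used to recognize $D(\lambda)$.

\begin{defin}
A set $\mathcal D$ of nonnegative arrays containing the zero array is
\emph{$\lambda$-closed} if the following hold for all $\bv\in\mathcal D$,
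$i\in I$ and $k\ge1$.
\begin{enumerate}
\item[(C0)] $\gamma_{i,1}(\lambda,\bv)\ge0$.
\item[(C1)] If $\gamma_{i,k}(\lambda,\bv)>0$ then
$\bv+\be_{i,k}\in\mathcal D$.
\item[(C2)] If $\gamma_{i,k+1}(\lambda,\bv)<0$ then
$\bv-\be_{i,k}\in\mathcal D$.
\end{enumerate}
\end{defin}

By iteration, we may add $\gamma_{i,k}$ copies of $\be_{i,k}$ in (C1), and
we may subtract $-\gamma_{i,k+1}$ copies in (C2).

\begin{lem}
\label{lem:closed}
A $\lambda$-closed set is equal to $D(\lambda)$.
\end{lem}
\begin{proof}
Let $\mathcal D$ be $\lambda$-closed. If $\kf_i\bv=\bv+\be_{i,k}$ then
$\gamma_{i,k}=\sigma_{i,k}-\sigma_{i,k-1}>0$. So $D(\lambda)\subset
\mathcal D$ by (C1).

Conversely, let $\bv\in\mathcal D$ be nonzero and let $(i,l)$ be the last
position in its support. Then $\sigma_{i,l}=v_{i,l}>0$, while
$\sigma_{i,k}=0$ for large $k$. Hence there is a largest $k$ at which
$\sigma_{i,k}$ is maximal, and $k\ge1$ by (C0). We have
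$\gamma_{i,k+1}<0$, so $\bv'=\bv-\be_{i,k}\in\mathcal D$. Passing from
$\bv$ to $\bv'$ lowers $\sigma_{i,r}$ by two for $r<k$, by one for $r=k$,
and not at all for $r>k$. Therefore $\kf_i\bv'=\bv$, and the result
follows by induction on $|\bv|$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Graded quiver varieties}
\label{sec:qv}

In Sections~\ref{sec:qv}--\ref{sec:generic} the Cartan matrix is assumed
to be symmetric. Let $H$ be the set of oriented edges of the graph with
$-a_{ij}$ edges between distinct vertices $i$ and $j$. An element $h\in H$
goes from $\out(h)$ to $\inc(h)$, and $\bar h$ is the opposite edge. Put
\[
\varepsilon(h)=1,\ k_h=k\ \text{ if }\inc(h)<\out(h),\qquad
\varepsilon(h)=-1,\ k_h=k-1\ \text{ otherwise}.
\]
Let $\V=\bigoplus\V_{i,k}$ be a complex vector space graded by positions,
of graded dimension $\bv$, and set $\V_{i,0}=0$. Let $\W=\bigoplus\W_i$
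have $\dim\W_i=\lambda_i$.

\begin{defin}
A \emph{framed module} on $\V$ is a collection of linear maps
\[
x_h:\V_{\out(h),k}\to\V_{\inc(h),k_h},\qquad t_i:\V_{i,1}\to\W_i
\]
such that $\sum_{\inc(h)=i}\varepsilon(h)x_hx_{\bar h}=0$ for all $i$. We
extend $t$ by zero to the higher levels. The module is \emph{stable} if no
nonzero graded $x$-stable subspace is killed by $t$. Let $Z(\bv,\lambda)$
be the variety of stable framed modules on $\V$.
\end{defin}

These are the points of the stable variety of \cite[Section~2]{S03} that
are homogeneous with respect to the level. For each position, a framed
module gives a complex
\begin{equation}
\label{eq:mesh}
\V_{i,k}\longrightarrow\U_{i,k}\longrightarrow\V_{i,k-1},\qquad
\U_{i,k}=\delta_{k,1}\W_i\oplus\bigoplus_{\out(h)=i}\V_{\inc(h),k_h}.
\end{equation}
The first map has components $t_i$ and $x_h$. The second is zero on $\W_i$
and has components $\varepsilon(\bar h)x_{\bar h}$ on the other summands.

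The module is stable if and only if the first map in \eqref{eq:mesh} is
injective for every position. Indeed, its kernel is $x$-stable and killed
by $t$. Conversely, each $x_h$ lowers the position, so the first nonzero
component of a graded $x$-stable subspace killed by $t$ lies in such a
kernel.

For a stable module let $\eta_{i,k}$ be the dimension of the middle
cohomology of \eqref{eq:mesh}, and let $c_{i,k-1}$ be the dimension of the
cokernel of its second map. Then $c_{i,0}=0$ and
\begin{equation}
\label{eq:euler}
\gamma_{i,k}(\lambda,\bv)=\eta_{i,k}-c_{i,k-1}.
\end{equation}

Now let $(x,t)$ and $(x',t')$ be framed modules on $\V$ and $\V'$, with
framings $\W$ and $\W'$ of dimensions $\lambda$ and $\lambda'$. Consider
the map
\begin{multline*}
\tau:\bigoplus_{h,k}\Hom(\V_{\out(h),k},\V'_{\inc(h),k_h})\oplus
\bigoplus_i\Hom(\V_{i,1},\W'_i)\\
\longrightarrow\bigoplus_{i,k}\Hom(\V_{i,k+1},\V'_{i,k})
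\end{multline*}
whose $i$-component is
$\tau(y,s)_i=\sum_{\inc(h)=i}\varepsilon(h)(x'_hy_{\bar h}+y_hx_{\bar h})$.

\begin{lem}
\label{lem:tau}
If $(x,t)$ is stable then $\tau$ is surjective, and its kernel has
dimension $d(\bv;\lambda',\bv')+\bv\cdot\bv'$.
\end{lem}
\begin{proof}
Under the trace pairing, a linear form on the target is a family of maps
$\xi:\V'_{i,k}\to\V_{i,k+1}$. It vanishes on the image of $\tau$ exactly
when $x_h\xi=\xi x'_h$ for all $h$. In that case the image of $\xi$ is a
graded $x$-stable subspace of $\V$. It lies in levels at least two and is
therefore killed by $t$. So $\xi=0$ and $\tau$ is surjective. The
difference between the dimensions of the source and the target is
$\sum_{i,k}v_{i,k}(\gamma_{i,k}(\lambda',\bv')+v'_{i,k})$.
\end{proof}

When the two modules coincide, $\tau$ is the differential of the equations
defining a framed module. Since stability is an open condition, we obtain
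the following.

\begin{cor}
\label{cor:smooth}
If $Z(\bv,\lambda)$ is nonempty, it is smooth of pure dimension
$d(\bv;\lambda,\bv)+\bv\cdot\bv$.
\end{cor}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Comparison of the two realizations}
\label{sec:ident}

We now show that the crystal $D(\lambda)$ indexes the irreducible
components of the varieties $Z(\bv,\lambda)$. As in \cite{S03}, the
argument consists of adding and removing vectors at the top of a module.

\begin{prop}
\label{prop:nonempty}
The set of $\bv$ with $Z(\bv,\lambda)\ne\emptyset$ is $\lambda$-closed.
Hence it is equal to $D(\lambda)$.
\end{prop}
\begin{proof}
The set contains the zero array. Take a point of $Z(\bv,\lambda)$.
Condition (C0) follows from \eqref{eq:euler}.

If $\gamma_{i,k}>0$ then $\eta_{i,k}>0$. Thus we may enlarge $\V_{i,k}$,
regarded as a subspace of $\U_{i,k}$, by one more vector in the kernel of
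$\U_{i,k}\to\V_{i,k-1}$. The components of this vector define the maps $x$
and $t$ on it. The maps into $\V_{i,k}$ are left unchanged, so all the
relations still hold. The first maps in \eqref{eq:mesh} remain injective.
This proves (C1).

If $\gamma_{i,k+1}<0$ then $c_{i,k}>0$. Replacing $\V_{i,k}$ by a
hyperplane containing the image of $\U_{i,k+1}$ gives a submodule, which
is stable. This proves (C2), and Lemma~\ref{lem:closed} applies.
\end{proof}

\begin{prop}
\label{prop:irreducible}
For $\bv\in D(\lambda)$, the variety $Z(\bv,\lambda)$ is irreducible.
\end{prop}
\begin{proof}
We use induction on $|\bv|$, the case $\bv=0$ being trivial. Let $(i,l)$
be the last position in the support of $\bv$. For a sequence
$c=(c_k)_{k\ge1}$, let $Z_c$ be the locus on which $c_{i,k}=c_k$ for all
$k$. Suppose that $Z_c$ is nonempty. Then $c_l=v_{i,l}>0$. Put
$\bv'=\bv-\sum_kc_k\be_{i,k}$, and abbreviate
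$\gamma_k=\gamma_{i,k}(\lambda,\bv)$ and
$\gamma'_k=\gamma_{i,k}(\lambda,\bv')$.

A point of $Z_c$ is given by the following three choices.
\begin{enumerate}
\item A graded subspace $\bS\subset\V$ of dimension $\bv'$. Its
$(i,k)$-component is to be the image of $\U_{i,k+1}$.
\item A stable framed module on $\bS$ for which all the maps
$\U_{i,k}\to\bS_{i,k-1}$ are surjective. This is an open condition.
\item For each $k$, an extension of $\bS_{i,k}\to\U_{i,k}$ to an injection
of $\V_{i,k}$ into the kernel of $\U_{i,k}\to\bS_{i,k-1}$.
\end{enumerate}
The kernel in (3) has the constant dimension $\gamma'_k+v'_{i,k}$. Since
$Z(\bv',\lambda)$ is irreducible by induction, $Z_c$ is irreducible, and
\[
\dim Z_c=\dim Z(\bv',\lambda)+\sum_kc_k(\gamma'_k+2v'_{i,k}).
\]
On the other hand, Corollary~\ref{cor:smooth} and \eqref{eq:adjoint} with
$s=0$ give
\[
\dim Z(\bv,\lambda)=\dim Z(\bv',\lambda)
+\sum_kc_k(\gamma'_k+\gamma'_{k+1}-c_{k+1}+2v'_{i,k}).
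\]
Since $\gamma_{k+1}=\gamma'_{k+1}-c_k-c_{k+1}$, the codimension of $Z_c$
is
\[
\sum_kc_k(c_k+\gamma_{k+1}).
\]
Each factor $c_k+\gamma_{k+1}$ is nonnegative by \eqref{eq:euler}. So the
codimension is zero only if $c_k=\max(0,-\gamma_{k+1})$ for all $k$. As
$Z(\bv,\lambda)$ has pure dimension, this one irreducible stratum is
dense.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Generic points}
\label{sec:generic}

In this section we build the generic point of $Z(\bv,\lambda)$ from
smaller modules, allowing maps between them in one direction only.

Let $\lambda=\lambda'+\lambda''$ with both summands dominant. Choose a
corresponding decomposition $\W=\W'\oplus\W''$ and write $t=(t',t'')$. For
a point of $Z(\bv,\lambda)$, let $\bS$ be the largest graded $x$-stable
subspace killed by $t''$. Then $(x,t')$ is stable on $\bS$. By the
maximality of $\bS$, the module induced by $(x,t'')$ on $\V/\bS$ is stable
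too. Let $Z(\bv',\bv'')$ be the locus on which $\bS$ and $\V/\bS$ have
dimensions $\bv'$ and $\bv''$.

\begin{prop}
\label{prop:strata}
Let $\bv=\bv'+\bv''$. The locus $Z(\bv',\bv'')$ is nonempty if and only if
$\bv'\in D(\lambda')$ and $\bv''\in D(\lambda'')$. In that case its
codimension in $Z(\bv,\lambda)$ is $d(\bv';\lambda'',\bv'')$.
\end{prop}
\begin{proof}
The condition is necessary by Proposition~\ref{prop:nonempty}. Suppose
that it holds. Choose a graded subspace $\bS$ of dimension $\bv'$, a
stable module on $\bS$ with framing $\W'$, and a stable module on $\V/\bS$
with framing $\W''$. After choosing a complement to $\bS$, an extension of
these data to $\V$ is given by maps $(y,s)$ from $\V/\bS$ to $\bS$ and to
$\W'$. The relations hold exactly when $\tau(y,s)=0$, where $\tau$ is
formed from the modules on $\V/\bS$ and $\bS$, in that order.

In any such extension, a graded $x$-stable subspace killed by $t''$ has
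zero image in $\V/\bS$. Hence $\bS$ is the largest subspace of this kind,
and the extension is stable. So our choices parametrize $Z(\bv',\bv'')$
bijectively. The subspace $\bS$ depends on $\bv'\cdot\bv''$ parameters,
and Lemma~\ref{lem:tau} gives
\[
\dim Z(\bv',\bv'')=\dim Z(\bv',\lambda')+\dim Z(\bv'',\lambda'')
+d(\bv'';\lambda',\bv')+2\,\bv'\cdot\bv''.
\]
By Corollary~\ref{cor:smooth} and the bilinearity of $d$, this is equal to
$\dim Z(\bv,\lambda)-d(\bv';\lambda'',\bv'')$.
\end{proof}

\begin{cor}
\label{cor:split}
We have $D(\lambda)=D(\lambda')+D(\lambda'')$, and
$d(\bv';\lambda'',\bv'')\ge0$ on $D(\lambda')\times D(\lambda'')$. Each
$\bv\in D(\lambda)$ has exactly one decomposition $\bv=\bv'+\bv''$ for
which this number is zero. If $\bv=\bu'+\bu''$ is any other decomposition,
then $\bv'\le\bu'$.
\end{cor}
\begin{proof}
The finitely many constructible sets $Z(\bv',\bv'')$ partition
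$Z(\bv,\lambda)$. This gives the first sentence. By
Proposition~\ref{prop:irreducible}, exactly one of these sets has
codimension zero, and it is dense. Finally, $\bS_p$ is the common kernel
of the maps $t''x_{h_1}\cdots x_{h_r}$ on $\V_p$. Its dimension is upper
semicontinuous, and so is least on the dense stratum.
\end{proof}

\begin{rem}
{\upshape The loci $Z(\bv',\bv'')$ play the part of the sets $A_T$ of
\cite[Section~7]{S03}. For $\mathfrak{sl}_{n+1}$ with its usual numbering,
a point of $Z(\bv,\omega_i)$ has at most one string at each level. These
are the strings attached in \cite[Section~5]{S03} to the entries of a
column of height $i$.}
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Enumeration by tableaux in arbitrary type}
\label{sec:enum}

We return to an arbitrary symmetrizable \g. The uniqueness in
Corollary~\ref{cor:split} allows us to pass to the fixed points of a graph
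automorphism.

\begin{theo}
\label{thm:split}
Let \g\ be any symmetrizable Kac-Moody algebra, and let
$\lambda=\lambda'+\lambda''$ with $\lambda'$ and $\lambda''$ dominant.
\begin{enumerate}
\item The set $D(\lambda)$ is $\lambda$-closed.
\item We have $D(\lambda)=D(\lambda')+D(\lambda'')$.
\item For $\bv'\in D(\lambda')$ and $\bv''\in D(\lambda'')$ we have
$d(\bv';\lambda'',\bv'')\ge0$. Each $\bv\in D(\lambda)$ has exactly one
decomposition $\bv=\bv'+\bv''$ with $d(\bv';\lambda'',\bv'')=0$.
\item The first summand of this decomposition is entrywise at most the
first summand of any decomposition of $\bv$ as in {\upshape(2)}.
\end{enumerate}
\end{theo}
\begin{proof}
We use the standard unfolding of the Cartan matrix
\cite[Section~14.1]{L93}. Take vertices $(i,r)$ with $i\in I$ and
$r\in\Z/m_i\Z$. For $i\ne j$ let $g=\gcd(m_i,m_j)$. Join $(i,r)$ and
$(j,r')$ by $-a_{ij}g/m_j$ edges if $r\equiv r'\bmod g$, and by no edges
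otherwise. This number is an integer and is symmetric in $i$ and $j$,
because $m_ia_{ij}=m_ja_{ji}$. Each vertex over $i$ is joined to the
vertices over $j$ by $-a_{ij}$ edges in all, and no two vertices over $i$
are adjacent. Number the vertices so that those over $i$ precede those
over $j$ when $i<j$. Let $\theta$ be the automorphism
$(i,r)\mapsto(i,r+1)$.

A hat will denote objects attached to this symmetric graph. A weight
$\lambda$ and an array $\bv$ lift to $\theta$-invariant ones
$\hat\lambda$ and $\hat\bv$, by repeating each entry over the
corresponding vertex. Then
\[
\hat\gamma_{(i,r),k}(\hat\lambda,\hat\bv)=\gamma_{i,k}(\lambda,\bv),
\qquad \hat d(\hat\bu;\hat\lambda,\hat\bv)=d(\bu;\lambda,\bv).
\]
Let $\mathcal D$ be the set of $\bv$ with
$\hat\bv\in\hat D(\hat\lambda)$. The set $\hat D(\hat\lambda)$ is
$\hat\lambda$-closed by Proposition~\ref{prop:nonempty}. Changing an entry
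at the vertex $(i,r)$ does not affect $\hat\gamma$ at the other vertices
over $i$. So (C1) or (C2) may be applied at each of these vertices in
turn, and $\mathcal D$ is $\lambda$-closed. By Lemma~\ref{lem:closed},
$\mathcal D=D(\lambda)$. This proves (1).

The functions $\hat\gamma$ are equivariant under $\theta$. Hence $\theta$
preserves $\hat d$ and, by Lemma~\ref{lem:closed}, it preserves the sets
$\hat D(\hat\lambda')$ and $\hat D(\hat\lambda'')$. For
$\bv\in D(\lambda)$, the unique decomposition of $\hat\bv$ on which
$\hat d$ vanishes is therefore $\theta$-invariant. It descends to a
decomposition of $\bv$. The remaining assertions follow by applying
Corollary~\ref{cor:split} to lifted arrays.
\end{proof}

\begin{defin}
Let $\lambda^1,\dots,\lambda^m$ be dominant weights. A \emph{tableau} of
shape $(\lambda^1,\dots,\lambda^m)$ is a sequence of \emph{columns}
$\bu^a\in D(\lambda^a)$. It is \emph{standard} if
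\[
d(\bu^a;\lambda^b,\bu^b)=0\quad\text{for all }a<b.
\]
\end{defin}

\begin{theo}
\label{thm:tableaux}
Adding the columns gives a bijection from the standard tableaux of shape
$(\lambda^1,\dots,\lambda^m)$ onto $D(\lambda^1+\dots+\lambda^m)$. The
first column of a standard tableau is entrywise at most the first column
of any tableau with the same shape and sum. If $a<b$ and
$\lambda^a=\lambda^b$, then $\bu^a\le\bu^b$ in every standard tableau.
\end{theo}
\begin{proof}
By bilinearity,
\[
d\Bigl(\bu^1;\sum_{b>1}\lambda^b,\sum_{b>1}\bu^b\Bigr)
=\sum_{b>1}d(\bu^1;\lambda^b,\bu^b).
\]
The terms on the right are nonnegative, so the left side vanishes exactly
when they all do. The first two assertions now follow from
Theorem~\ref{thm:split} by induction on $m$. For the last one, apply
Theorem~\ref{thm:split}(4) to the decompositions $\bu^a+\bu^b$ and
$\bu^b+\bu^a$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

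\section{The defining inequalities}
\label{sec:ineq}

Theorem~\ref{thm:split}(1) applies equally to the Langlands dual of \g. We
combine this with the method of \cite{NZ97,Na99} to describe $D(\lambda)$
by linear inequalities. In finite type, a description by trails was given
in \cite{BZ01}.

For $i\in I$, $s\ge0$ and $\bu\in D^\vee(\omega_i)$, define
\[
\varphi_{i,s,\bu}(\lambda,\bv)=v_{i,s}
+\sum_{j,\,k\ge1}u_{j,k}\,\gamma_{j,k+s}(\lambda,\bv).
\]
By \eqref{eq:adjoint}, we also have
\begin{equation}
\label{eq:phi}
\varphi_{i,s,\bu}(\lambda,\bv)=\delta_{s,0}\sum_j\lambda_ju_{j,1}
+\sum_{j,\,k\ge0}\gamma^\vee_{j,k+1}(\omega_i,\bu)\,v_{j,k+s}.
\end{equation}
Let $\Delta(\lambda)$ be the set of arrays with rational entries on which
all these forms are nonnegative.

\begin{theo}
\label{thm:ineq}
The integer points of $\Delta(\lambda)$ are exactly the elements of
$D(\lambda)$.
\end{theo}
\begin{proof}
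We show that the integer points form a $\lambda$-closed set. The zero
array lies in $\Delta(\lambda)$ by \eqref{eq:phi}. Taking $\bu=0$ shows
that the points of $\Delta(\lambda)$ are nonnegative. Taking $s=0$ and
$\bu=\be_{i,1}$ gives (C0).

Let $\bv$ be an integer point and $(j,l)$ a position. Fix a form
$\varphi=\varphi_{i,s,\bu}$ and let $c$ be its coefficient of $v_{j,l}$.
If $l<s$ then $c=0$. Otherwise $c=\gamma^\vee_{j,k+1}(\omega_i,\bu)$,
where $k=l-s$.

Suppose that $\gamma_{j,l}(\lambda,\bv)>0$. We must show that
$\varphi(\lambda,\bv)+c\ge0$, and we may assume that $c<0$. Then $k\ge1$
by (C0) for the dual algebra. By (C2) for the dual algebra,
$\bu'=\bu+c\,\be_{j,k}$ lies in $D^\vee(\omega_i)$. Hence
\[
0\le\varphi_{i,s,\bu'}(\lambda,\bv)
=\varphi(\lambda,\bv)+c\,\gamma_{j,l}(\lambda,\bv)
\le\varphi(\lambda,\bv)+c.
\]
This proves (C1).

Suppose instead that $\gamma_{j,l+1}(\lambda,\bv)<0$. We must show that
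$\varphi(\lambda,\bv)-c\ge0$, and we may assume that $c>0$. By (C1) for
the dual algebra, $\bu'=\bu+c\,\be_{j,k+1}$ lies in $D^\vee(\omega_i)$.
Hence
\[
0\le\varphi_{i,s,\bu'}(\lambda,\bv)
=\varphi(\lambda,\bv)+c\,\gamma_{j,l+1}(\lambda,\bv)
\le\varphi(\lambda,\bv)-c.
\]
This proves (C2), and Lemma~\ref{lem:closed} completes the proof.
\end{proof}

\begin{cor}
\label{cor:polytope}
The set $\Delta(\lambda)$ is the rational convex hull of $D(\lambda)$, and
$\Delta(\lambda+\mu)=\Delta(\lambda)+\Delta(\mu)$. In finite type,
$\Delta(\lambda)$ is a lattice polytope with the integer decomposition
property.
\end{cor}
\begin{proof}
Let $\bv\in\Delta(\lambda)$ and choose $m\ge1$ so that $m\bv$ is integral.
The forms are linear in $(\lambda,\bv)$, so $m\bv\in D(m\lambda)$. By
Theorem~\ref{thm:split}(2), $m\bv$ is a sum of $m$ elements of
$D(\lambda)$. This proves the first and last assertions. The second
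follows from Theorem~\ref{thm:split}(2) by taking convex hulls.
\end{proof}

\begin{cor}
\label{cor:cone}
The set $\Psi(B(\infty))$ consists of the arrays $\bv$ such that
\[
\sum_{j,\,k\ge0}\gamma^\vee_{j,k+1}(\omega_i,\bu)\,v_{j,k+s}\ge0
\quad\text{for all }i\in I,\ s\ge1,\ \bu\in D^\vee(\omega_i).
\]
\end{cor}
\begin{proof}
The set $\Psi(B(\infty))$ is the union of the $D(\lambda)$, and the forms
with $s\ge1$ do not involve $\lambda$. So it suffices to show that a given
$\bv$ satisfies the inequalities with $s=0$ when all $\lambda_i$ are
large. These are trivial for $\bu=0$. A nonzero
$\bu\in D^\vee(\omega_i)$ has $u_{i,1}\ge1$, since it is obtained from
$\be_{i,1}$ by adding unit arrays. It remains to see that the last sum in
\eqref{eq:phi} takes only finitely many values as $\bu$ varies.

The inequality $\varphi_{j,k-1,\be_{j,1}}\ge0$ bounds the entry in
position $(j,k)$ in terms of the weight and the earlier entries. Applying
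this to the dual algebra, we see that each entry of $\bu$ is bounded on
$D^\vee(\omega_i)$. Since $\bv$ has finite support, the sum involves only
finitely many of these entries.
\end{proof}

\begin{rem}
{\upshape The coefficients in Corollary~\ref{cor:cone} are the exponents
of the monomials in the fundamental monomial crystals of the dual algebra
\cite{N03,K03}. This is the description proposed in \cite{Kan25}.
Moreover, the two substitutions $\bu\mapsto\bu'$ in the proof of
Theorem~\ref{thm:ineq} are the piecewise linear operators $S_k$ of
\cite{NZ97}. Thus our forms with $s\ge1$ include all those generated from
the coordinates by these operators. By (C0), their coefficients at level
one are nonnegative, which is the positivity assumption of \cite{NZ97}.}
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Toric degenerations}
\label{sec:toric}

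From now on \g\ is of finite type, with simply connected group $G$. Fix
nonzero dominant weights $\eta_1,\dots,\eta_r$ and consider the ring
\[
R=\bigoplus_{\mathbf m\in(\Z_{\ge0})^r}V(\eta_{\mathbf m})^*,\qquad
\eta_{\mathbf m}=\sum_a\mathbf m_a\eta_a.
\]
When the $\eta_a$ are the fundamental weights, this is the coordinate ring
of $G/B$ in its Pl\"ucker embedding. When $r=1$, it is the coordinate ring
of the closed orbit in $\PP(V(\eta_1))$.

\subsection{The toric ideal}
Let $\Gamma$ be the set of pairs $(\mathbf m,\bv)$ with
$\bv\in D(\eta_{\mathbf m})$. By Theorem~\ref{thm:split}, it is a
semigroup generated by the columns $\bu\in D(\eta_a)$, $1\le a\le r$. Let
$S$ be the polynomial ring with one variable $X_{a,\bu}$ for each such
column. Let $J_0$ be the kernel of the surjection $S\to\C[\Gamma]$.

Order the variables first by $a$ and then by $|\bu|$, breaking ties
arbitrarily. We use the reverse lexicographic order on monomials. Thus, of
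two monomials of the same degree, the smaller is the one with the larger
exponent at the smallest variable where they differ. Call a monomial
\emph{standard} if its variables, listed in increasing order, form a
standard tableau. By Theorem~\ref{thm:tableaux}, each element of $\Gamma$
is the image of exactly one standard monomial.

\begin{theo}
\label{thm:toric}
The ring $\C[\Gamma]$ is normal. The initial ideal of $J_0$ is generated
by the nonstandard quadratic monomials. Hence $J_0$ has a Gr\"obner basis
of quadratic binomials, and $\C[\Gamma]$ is Koszul.
\end{theo}
\begin{proof}
By Theorem~\ref{thm:ineq}, the finitely generated semigroup $\Gamma$ is
the set of all integer points of a convex cone. So $\C[\Gamma]$ is normal.

We claim that a standard monomial $M$ is smaller than every other monomial
$M'$ with the same image in $\Gamma$. Let $X_{a,\bu}$ and $X_{a,\bu'}$ be
the smallest variables of $M$ and $M'$. The index $a$ is the same for
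both, since $M$ and $M'$ have the same multidegree. By
Theorem~\ref{thm:tableaux}, $\bu\le\bu'$. If $\bu\ne\bu'$, then
$X_{a,\bu}$ is smaller than every variable of $M'$, so $M<M'$. If
$\bu=\bu'$, we cancel this variable and use induction on the degree.

The ideal $J_0$ is spanned by the differences of monomials with the same
image. By the claim, its initial ideal is spanned by the nonstandard
monomials. Standardness is a condition on pairs of columns, so each such
monomial has a nonstandard quadratic divisor.
\end{proof}

\subsection{The degeneration}
Let $N^-\subset G$ be the unipotent subgroup generated by the
$\exp(zf_i)$. We regard $V(\lambda)^*$ as a space of functions on $N^-$ by
evaluating on the orbit of a highest weight vector. Multiplication in $R$
is then multiplication of functions. Let $\partial_i$ be differentiation
along right multiplication by $\exp(zf_i)$. We need the following
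properties of the upper global basis $\{p_b\}_{b\in B(\infty)}$ of
$\C[N^-]$; see \cite{K93b,FN17}.
\begin{enumerate}
\item The $p_b$ with $b\in B(\lambda)$ form a basis of $V(\lambda)^*$. The
function attached to the highest element of $B(\infty)$ is $1$.
\item If $c=\varepsilon_i^*(b)$, then
$\partial_i^{\,c}p_b/c!=p_{(\ke_i^*)^cb}$ and $\partial_i^{\,c+1}p_b=0$.
\end{enumerate}
We write $p_\bv$ for $p_b$ when $\Psi(b)=\bv$. Write $\bv\prec\bv'$ if
$\bv$ has the smaller entry at the first position where the two arrays
differ. The next lemma is the computation of the valuation in \cite{FN17}.

\begin{lem}
\label{lem:product}
For $\bu\in D(\lambda)$ and $\bv\in D(\mu)$, the difference
$p_\bu p_\bv-p_{\bu+\bv}$ is a linear combination of the $p_{\bv'}$ with
$\bv'\in D(\lambda+\mu)$ and $\bv'\prec\bu+\bv$.
\end{lem}
\begin{proof}
Choose $L$ so that all the arrays in $D(\lambda+\mu)$ are supported in the
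first $L$ positions. The same then holds for $D(\lambda)$ and $D(\mu)$.
Let $i_1,\dots,i_L$ be the vertices of these positions, and evaluate our
functions at
\[
\exp(z_Lf_{i_L})\cdots\exp(z_1f_{i_1}).
\]
Apply property (2) successively to $z_1,z_2,\dots$. It shows that the
lexicographically highest term of $p_\bv$ is $z^\bv$, with coefficient
one. The highest term of $p_\bu p_\bv$ is therefore $z^{\bu+\bv}$. Since
the basis elements of $V(\lambda+\mu)^*$ have distinct highest terms, the
result follows.
\end{proof}

Define $S\to R$ by sending $X_{a,\bu}$ to $p_\bu\in V(\eta_a)^*$, and let
$J$ be the kernel.

\begin{theo}
\label{thm:degen}
The standard monomials map to a basis of $R$. There are integer weights on
the variables for which the initial ideal of $J$ is $J_0$. Consequently
there is a flat family over the affine line, defined by quadrics in the
variables $X_{a,\bu}$, with special fiber $\C[\Gamma]$ and all other
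fibers isomorphic to $R$. In particular, for every $G$, the flag variety
$G/B$ degenerates to a normal toric variety inside
$\prod_i\PP(V(\omega_i))$.
\end{theo}
\begin{proof}
By Lemma~\ref{lem:product}, a monomial with image
$(\mathbf m,\bv)\in\Gamma$ maps to $p_\bv$ plus a combination of the
$p_{\bv'}$ with $\bv'\prec\bv$. Each element of $\Gamma$ comes from exactly
one standard monomial. So the standard monomials map to a basis of $R$.

Let $M$ be a nonstandard quadratic monomial, and let $M_0$ be the standard
monomial with the same image $(\mathbf m,\bv)$. Expanding in our basis, we
obtain an element
\begin{equation}
\label{eq:straighten}
M-M_0-\sum_{M'}c_{M'}M'\in J.
\end{equation}
Here $M'$ runs over standard monomials with image $(\mathbf m,\bv')$ and
$\bv'\prec\bv$. Only finitely many arrays occur in these relations. So we
can choose an integral linear form $\xi$ which is strictly increasing on
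them with respect to $\prec$.

Give $X_{a,\bu}$ the weight $\xi(\bu)$. The part of highest weight of
\eqref{eq:straighten} is then $M-M_0$. These binomials generate $J_0$ by
Theorem~\ref{thm:toric}, so the initial ideal of $J$ contains $J_0$. Both
$S/J$ and $S/J_0$ have dimension $|D(\eta_{\mathbf m})|$ in multidegree
$\mathbf m$. Hence the two ideals are equal.

It follows that the relations \eqref{eq:straighten} are a Gr\"obner basis
of $J$ for the weight order refined by our monomial order. Homogenizing
them with respect to $\xi$ gives the required flat family
\cite[Theorem~15.17]{E95}.
\end{proof}

The polytopes that occur here are suited to the mirror construction for
complete intersections. Recall from \cite{Bo93} that a
\emph{nef-partition} is a decomposition of a reflexive polytope into a
Minkowski sum of lattice polytopes, each containing the origin. The use of
the Ehrhart polynomial below follows \cite{St22}.

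\begin{cor}
\label{cor:fano}
Let $P\subset G$ be a proper parabolic subgroup, and let $\lambda$ define
an ample line bundle on $G/P$. Then $G/P$ degenerates inside
$\PP(V(\lambda))$ to the projectively normal toric variety of
$\Delta(\lambda)$. This toric variety does not depend on $\lambda$, and it
is Gorenstein and Fano. Furthermore, if the anticanonical weight $\kappa$
of $G/P$ is a sum $\lambda^1+\dots+\lambda^m$ of nonzero dominant weights,
then suitable lattice translates of the $\Delta(\lambda^a)$ form a
nef-partition.
\end{cor}
\begin{proof}
The first statement is the case $r=1$ of Theorems~\ref{thm:toric} and
\ref{thm:degen}. By Corollary~\ref{cor:polytope},
$\Delta(\lambda)=\sum_i\lambda_i\Delta(\omega_i)$. Hence its linear span
and its normal fan depend only on the set of $i$ with $\lambda_i>0$, that
is, only on $P$.

The Ehrhart polynomial of the lattice polytope $\Delta(\kappa)$ is
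$E(k)=\dim V(k\kappa)$. This is the Hilbert polynomial of the
anticanonical bundle. So $E$ has degree $N=\dim G/P$, and Serre duality
gives $E(-k)=(-1)^NE(k-1)$. By Hibi's theorem \cite{H92}, an
$N$-dimensional lattice polytope with this property has a unique interior
lattice point $\bv$, and its translate by $-\bv$ is reflexive. Thus the
toric variety is Gorenstein and Fano.

Finally, by Theorem~\ref{thm:split} we can write $\bv=\sum_a\bv^a$ with
$\bv^a\in D(\lambda^a)$. The lattice polytopes $\Delta(\lambda^a)-\bv^a$
contain the origin, and their sum is $\Delta(\kappa)-\bv$.
\end{proof}

\begin{rem}
{\upshape As an example, take type $B_2$ with $a_{12}=-1$ and $a_{21}=-2$.
Listing the entries in the first four positions, we have
\begin{align*}
D(\omega_1)&=\{0000,\ 1000,\ 1100,\ 1200,\ 1210\},\\
D(\omega_2)&=\{0000,\ 0100,\ 0110,\ 0111\}.
\end{align*}
There are $14$, $16$ and $10$ distinct sums of two columns, of weights
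$2\omega_1$, $\omega_1+\omega_2$ and $2\omega_2$ respectively. These are
the dimensions of the corresponding modules. The three-dimensional quadric
$G/P$ degenerates to $X_{1,1100}^2=X_{1,1000}X_{1,1200}$, and
$X_{1,1100}^2$ is the nonstandard monomial. So the initial ideal of
Theorem~\ref{thm:toric} is not squarefree in general. We do not know
whether the polytopes $\Delta(\lambda)$ always admit unimodular
triangulations.}
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
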